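\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The 2D cubic NLS with random data of infinite mass]{Scattering for the cubic Schr\"odinger equation in 2D with randomized data of infinite mass}
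\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on $\R^2$ is almost surely globally well-posed for the Wiener randomization of any radial function in $H^s$, $s>-1/62$. When the randomization is performed on the unit cubes of phase space, the solutions also scatter. The randomized data are large, are not radial, may have infinite mass, and satisfy no decay assumption. The equation is mass-critical, so this lies below the range of Dodson's theorem and below all the conservation laws. We adapt the energy--Morawetz bootstrap that Camps developed for the energy-subcritical problem in $\R^3$. In the plane, the Morawetz estimate does not control the critical spacetime norm, and we make up for this with bilinear virial estimates and an iteration in frequency. To our knowledge, this is the first large data theory below $L^2$ for this equation that relies neither on an invariant or quasi-invariant measure nor on spatial localization.
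\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the defocusing cubic Schr\"odinger equation in the plane,
\begin{equation}\tag{NLS}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=\cN(u):=|u|^2u,\qquad (t,x)\in\R\times\R^2,\\
u(0)=u_0 .
\end{cases}
\end{equation}
Smooth solutions conserve the mass $\norm{u}_{L^2}^2$ and the energy
\[
E(u)=\frac12\int_{\R^2}|\nabla u|^2dx+\frac14\int_{\R^2}|u|^4dx .
\]
The rescaled function $\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$ solves the same equation and has the same mass, so that $L^2$ is the \emph{critical} space. The problem is locally well-posed in $H^s$ for $s\ge0$ \cite{CW} and ill-posed for $s<0$ \cite{CCT}. We shall construct global solutions for large random data in the \emph{supercritical} range $s<0$.

By a \emph{solution} on an interval $J\ni0$ we mean a function $u$ that belongs to $L^4(I\times\R^2)$ for every compact interval $I\subset J$ and satisfies
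\[
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}\cN(u(t'))\,dt' .
\]

\subsection{Known results}

\subsubsection*{Global well-posedness and scattering at the critical regularity}
The large data problem in $L^2$ was solved by Killip, Tao and Visan \cite{KTV} for radial data, and by Dodson in general. Another proof has recently been proposed in \cite{Wang}.

\begin{theorem}[Dodson \cite{Dodson}]\label{thm:dodson}
For every $B>0$ there is $C(B)<\infty$ with the following property. If $\norm{u_0}_{L^2}\le B$, then \eqref{nls} has a global solution $u\in C(\R;L^2)$, and $\norm{u}_{L^4(\R\times\R^2)}\le C(B)$.
\end{theorem}

The proof in \cite{Dodson} is by compactness and gives no usable bound on $C(B)$. For this reason one cannot go below $L^2$ by truncating the data and perturbing off Theorem~\ref{thm:dodson}. The truncated data have a large mass $B^2$, and the remainder would have to be small in terms of $C(B)$.

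\subsubsection*{Probabilistic Cauchy theory}
Since the works of Bourgain \cite{Bo96} and of Burq and Tzvetkov \cite{BT}, it is known that randomizing the data may restore well-posedness below the critical regularity. We use two standard procedures. The first was introduced in \cite{LM,BOP}. The second is the microlocal randomization of Bringmann \cite{Br}, which also decouples the data in physical space, as in \cite{Murphy}.

\begin{definition}\label{def:rand}
Let $\psi\in C_c^\infty((-1,1)^2)$ be non-negative with $\sum_{k\in\Z^2}\psi(\cdot-k)=1$. Set $\psi_l=\psi(\cdot-l)$, and let $Q_k$ be the Fourier multiplier with symbol $\psi_k$. Let $\gamma_k,\gamma_{k,l}$ be independent standard complex Gaussian variables. The \emph{Wiener randomization} and the \emph{microlocal randomization} of $f_0\in H^s(\R^2)$ are, respectively,
\[
f_0^\omega=\sum_{k\in\Z^2}\gamma_k(\omega)\,Q_kf_0
\qquad\text{and}\qquad
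f_0^\omega=\sum_{k,l\in\Z^2}\gamma_{k,l}(\omega)\,Q_k(\psi_lf_0).
\]
\end{definition}

Both series converge in mean square in $H^s$. Neither is regularizing: if $f_0\notin L^2$, then $f_0^\omega\notin L^2$ almost surely (see \cite[Appendix B]{BT}). Below $L^2$, some structure has to be imposed on $f_0$. Indeed, a Galilean boost of a fixed bump function has an arbitrarily small $H^s$ norm, and randomizing it does not make any of its Strichartz norms smaller. As in \cite{DLM19,DLM20,KMV,Camps}, we take $f_0$ radial. The randomization destroys this symmetry.

\subsubsection*{Globalization arguments in the stochastic setting}
Large data results for mass-critical equations below $L^2$ have been obtained by means of the lens transform and of Gaussian measures attached to the harmonic oscillator. We refer to Burq, Thomann and Tzvetkov \cite{BTT} in one dimension, and to Deng \cite{Deng} for radial solutions of \eqref{nls}. These results concern one particular measure, whose samples miss $L^2$ by a logarithm. Non-radial random data for \eqref{nls} were treated in \cite{PRT}, but not at negative regularity.

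Without an invariant measure, one has to use conservation laws. For the mass-subcritical cubic equation in one dimension, Bourgain's high-low method \cite{Bo98} was applied to data of infinite mass in \cite{VV,CO}. For energy-critical equations with randomized radial data, almost sure scattering was obtained in \cite{DLM20,KMV,DLM19} by combining the deterministic theory with energy and Morawetz estimates.

The work closest to ours is that of Camps \cite{Camps}, on the cubic equation in $\R^3$ with randomized radial data in $H^s$, $s>3/7$; see also Shen, Soffer and Wu \cite{SSW}. There the nonlinear part of the solution has infinite energy. Camps first shows that a uniform Sobolev bound on this part implies scattering. He then proves the bound by a double bootstrap, on a frequency-truncated energy and on an interaction Morawetz estimate. The derivatives that fall on the random wave are paid for by a gain of half a derivative in $L^2_tL^\infty_x$. We carry this scheme over to the mass-critical problem.

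\subsection{Main result and outline of the proof}

\begin{theorem}\label{thm:main}
Let $-1/62<s<0$, let $f_0\in H^s(\R^2)$ be radial, and let $f_0^\omega$ be either of the randomizations of Definition~\ref{def:rand}. For almost every $\omega$, equation \eqref{nls} with data $f_0^\omega$ has a unique global solution $u$, and
\[
u-e^{it\Delta}f_0^\omega\in C(\R;L^2(\R^2)).
\]
For the microlocal randomization, we have moreover $u\in L^4(\R\times\R^2)$, and there exist $u_\pm\in L^2(\R^2)$ such that
\[
\lim_{t\to\pm\infty}\norm{u(t)-e^{it\Delta}(f_0^\omega+u_\pm)}_{L^2}=0 .
\]
\end{theorem}

Probability is used only to check the assumption of the following deterministic statement, in which $P_\lambda$ is the Littlewood--Paley multiplier.

\begin{theorem}\label{thm:det}
Let $0<a<1/62$, $A>0$, and let $J\ni0$ be a closed interval, bounded or not. Suppose that $f=e^{it\Delta}f_0$ satisfies, for all dyadic $\lambda\ge1$,
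\begin{equation}\tag{H}\label{H}
\norm{P_\lambda f_0}_{L^2}\le A\lambda^{a},\qquad
\norm{P_\lambda f}_{L^2_tL^\infty_x(J)}+\norm{P_\lambda f}_{L^{3/2}_tL^\infty_x(J)}\le A\lambda^{a-\frac12}.
\end{equation}
Then \eqref{nls} with data $f_0$ has a unique solution $u$ on $J$. It belongs to $L^4(J\times\R^2)$, and it is the limit in this space of the smooth solutions with data $P_{\le n}f_0$. The function $e^{-it\Delta}(u-f)$ is continuous with values in $L^2$, and has a limit in $L^2$ at each infinite endpoint of $J$.
\end{theorem}

We do not expect the exponent $1/62$ to be optimal. For the Wiener randomization we verify \eqref{H} only on bounded intervals, so scattering is not proved in that case.

\subsubsection*{Outline of the proof}
By Theorem~\ref{thm:dodson} and a stability argument, it is enough to bound the mass of $u-f$. The mass increment cannot be estimated on its own, and we bring in the energy and the Morawetz estimate, although $u-f$ need not have finite energy. For a large parameter $N$, we write $u=w+g+y$. Here $g=P_{>N}f$, the function $w$ has finite energy, and $y$ collects the interactions at frequencies larger than some $R=N^{1+O(a)}$. This splitting is a continuous-in-time version of the high-low method, and it takes the place of the $I$-operator of \cite{CKSTT,Camps}.

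Up to factors $N^{O(a)}$, the interaction Morawetz estimate bounds $|w|^2$ in $L^3_tL^2_x$ by $N^{1/3}$, while $g$ has size $N^{-1/2}$ in $L^{3/2}_tL^\infty_x$. The resulting gain $N^{-1/6}$ closes the bootstrap.

The main difference with \cite{Camps} is that the Morawetz estimate does not control $\norm{w}_{L^4_{t,x}}$. We cannot cut the time axis into polynomially many intervals on which the equation is perturbative, and none of our error terms may involve this norm. We use instead the bilinear virial identity of Planchon and Vega \cite{PV}, which handles waves travelling at different velocities. This identity is also behind the long-time estimates of \cite{Dodson}. We use it uniformly with respect to translations, as Ifrim and Tataru do in \cite{IT}. Long-time product estimates obtained from interaction Morawetz inequalities also underlie the recent deterministic work of Su and Zhao \cite{SZ} in $\R^3$.

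Waves travelling together are controlled in Proposition~\ref{prop:high}, which shows that the high frequencies of $w$ are small in $L^4_{t,x}$. Its proof is an iteration of Giaquinta--Giusti type \cite{GG} over nested squares in frequency space, in which $\norm{w}_{L^4_{t,x}}$ only needs to be finite.

\subsubsection*{Organization of the paper}
In Section~\ref{sec:prob} we verify \eqref{H}. Section~\ref{sec:cauchy} contains the conditional scattering result. The almost conservation laws are proved in Section~\ref{sec:laws}, and the bootstrap is closed in Section~\ref{sec:boot}.

\subsection*{Notations}
For $\mu>0$, $P_{\le\mu}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le\mu$ and to $0$ for $|\xi|\ge2\mu$, obtained by dilating a fixed function. We set $P_{>\mu}=1-P_{\le\mu}$, $P_1=P_{\le1}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for dyadic $\lambda\ge2$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. For a multiplier $D$, we denote by $|||D|||$ the total variation of its convolution kernel. We write $h^{x_0}=h(t,\cdot+x_0)$. On an interval with left endpoint $t_1$,
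\[
\cI G(t)=-i\int_{t_1}^te^{i(t-t')\Delta}G(t')\,dt' .
\]

\section{Preliminaries and probabilistic estimates}\label{sec:prob}

\subsection{The free Schr\"odinger evolution}
We use the Strichartz estimates
\[
\norm{e^{it\Delta}\phi}_{L^4_{t,x}}\lesssim\norm{\phi}_{L^2},\qquad
\norm{\cI G}_{L^\infty_tL^2_x\cap L^4_{t,x}}\lesssim\norm{G}_{L^1_tL^2_x+L^{4/3}_{t,x}},
\]
and the local smoothing estimate \cite{CS}: for $\lambda\ge2$ and $\rho>0$,
\begin{equation}\label{smoothing}
\int_\R\int_{|x|\le\rho}|e^{it\Delta}P_\lambda\phi|^2dx\,dt\lesssim\frac\rho\lambda\norm{P_\lambda\phi}_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lem:dual}
Let $m$ be a function on $I\times\R^2$ and $P$ a multiplier with bounded real symbol. Assume that $\norm{m\,e^{it\Delta}P\phi}_{L^2_{t,x}(I)}\le\kappa\norm{\phi}_{L^2}$ for all $\phi$. If $|G|\le|m||H|$, then
\[
\norm{\cI(PG)}_{L^\infty_tL^2_x\cap L^4_{t,x}(I)}\lesssim\kappa\norm{H}_{L^2_{t,x}(I)} .
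\]
\end{lemma}

\begin{proof}
We may assume that $G=mH$. By duality, $\norm{\int_{I'}e^{-it\Delta}PG\,dt}_{L^2}\le\kappa\norm{H}_{L^2_{t,x}(I')}$ for $I'\subset I$. This gives the first bound. The second follows from the Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, since $2<4$.
\end{proof}

\subsection{Estimates for randomized radial data}
The gain below is of the same nature as the one found in \cite{DLM20} and used in \cite{DLM19,Camps}.

\begin{proposition}\label{prop:random}
Let $-1/2<s<0$, $a>-s$, and let $f_0\in H^s$ be radial. Let $J$ be a bounded interval in the case of the Wiener randomization, and $J=\R$ in the case of the microlocal one. Then $f^\omega=e^{it\Delta}f_0^\omega$ almost surely satisfies \eqref{H} for some $A=A(\omega)$.
\end{proposition}

\begin{proof}
In each case we write $P_\lambda f^\omega=\Phi_\lambda$ or $P_\lambda f^\omega=P_\lambda\Phi_\lambda$, where $\Phi_\lambda=\sum_n\gamma_n\phi_n(t,x)$ is a Gaussian series. We show that $\Sigma_\lambda=(\sum_n|\phi_n|^2)^{1/2}$ satisfies, for every $\epsilon>0$,
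\begin{equation}\label{square}
\sup_t\norm{\Sigma_\lambda(t)}_{L^2}^2\lesssim\lambda^{-2s},\qquad
\int_J\jb{t}^{1/2}\norm{\Sigma_\lambda(t)}_{L^\infty}^2dt\lesssim_\epsilon\lambda^{-1-2s+\epsilon}.
\end{equation}
Let us first see that this suffices. For $2<r<\infty$, Bernstein's inequality and Gaussianity give
\[
\E\norm{P_\lambda f^\omega(t)}_{L^\infty}^2\lesssim_r\lambda^{4/r}\norm{\Sigma_\lambda(t)}_{L^r}^2
\le\lambda^{4/r}\norm{\Sigma_\lambda(t)}_{L^2}^{4/r}\norm{\Sigma_\lambda(t)}_{L^\infty}^{2-4/r}.
\]
Taking $r$ large and using H\"older's inequality in time, we get
\[
\E\norm{\jb{t}^{1/5}P_\lambda f^\omega}_{L^2_tL^\infty_x(J)}^2\lesssim_\epsilon\lambda^{-1-2s+\epsilon}.
\]
Since $a>-s$, the sum
\[
\sum_\lambda\Big(\lambda^{-2a}\norm{P_\lambda f_0^\omega}_{L^2}^2+\lambda^{1-2a}\norm{\jb{t}^{1/5}P_\lambda f^\omega}_{L^2_tL^\infty_x(J)}^2\Big)
\]
has finite expectation. As $\jb t^{-1/5}\in L^6(\R)$, this implies \eqref{H}.

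The symmetry enters through the elementary bound
\begin{equation}\label{rot}
\int_{SO(2)}\jb{x-OX}^{-4}dO\lesssim\jb{X}^{-1},\qquad x,X\in\R^2 .
\end{equation}

\smallskip\noindent\textbf{Wiener randomization.}
Take $\phi_k=Q_k\phi$, where $\phi=e^{it\Delta}P_\lambda f_0$ is radial. The first bound in \eqref{square} is Plancherel's theorem. For fixed $x$, the numbers $Q_k\phi(x)$ are the Fourier coefficients of the periodization of $x'\mapsto\check\psi(x')\phi(x-x')$. By Parseval's identity, the Cauchy--Schwarz inequality and \eqref{rot},
\[
\Sigma_\lambda(t,x)^2\lesssim\int|\phi(t,x')|^2\jb{x-x'}^{-4}dx'\lesssim\int|\phi(t,x')|^2\jb{x'}^{-1}dx' .
\]
We integrate over $J$. For $\lambda\ge2$ we use \eqref{smoothing} on each dyadic annulus in $\{|x'|\le\lambda\}$, and conservation of mass elsewhere. For $\lambda=1$ conservation of mass suffices. The result is $O_J(\lambda^{-1-2s}\log(2+\lambda))$.

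\smallskip\noindent\textbf{Microlocal randomization.}
Take $\phi_{k,l}=e^{it\Delta}Q_k(\psi_lf_0)$, keeping only those $k$ for which $P_\lambda Q_k\ne0$. Set
\[
\Gamma_{x',\xi'}(x)=e^{i\xi'\cdot x-|x-x'|^2/2},\qquad \cH(x',\xi')=|\langle f_0,\Gamma_{x',\xi'}\rangle|^2 .
\]
We have $f_0=c\iint\langle f_0,\Gamma_{x',\xi'}\rangle\Gamma_{x',\xi'}\,dx'd\xi'$ and $\iint\jb{\xi'}^{2s}\cH\lesssim\norm{f_0}_{H^s}^2$. Since $f_0$ is radial, $\cH(Ox',O\xi')=\cH(x',\xi')$ for every rotation $O$.

Every Schwartz seminorm of $e^{-ik\cdot x}Q_k(\psi_l\Gamma_{x',\xi'})(x+l)$ is $O(\jb{l-x'}^{-20}\jb{k-\xi'}^{-20})$. The free evolution of a Schwartz function is $O(\jb t^{-1}\jb{x/\jb t}^{-2})$. By Galilean invariance and the Cauchy--Schwarz inequality,
\[
|\phi_{k,l}(t,x)|^2\lesssim\jb t^{-2}\Big\langle\frac{x-l-2kt}{\jb t}\Big\rangle^{-4}\iint\cH(x',\xi')\jb{l-x'}^{-20}\jb{k-\xi'}^{-20}dx'd\xi' .
\]
We replace $(l,k)$ by $(x',\xi')$ in the bracket, at the cost of a factor $\jb{l-x'}^4\jb{k-\xi'}^4$, and we sum. With $\vartheta_\lambda(\xi')=\jb{\operatorname{dist}(|\xi'|,[\lambda/2,2\lambda])}^{-10}$, this gives
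\[
\Sigma_\lambda(t,x)^2\lesssim\jb t^{-2}\iint\cH\,\vartheta_\lambda(\xi')\Big\langle\frac{x-x'-2\xi't}{\jb t}\Big\rangle^{-4}dx'd\xi' .
\]
Note that $\iint\cH\vartheta_\lambda\jb{\xi'}^{\sigma}\lesssim\lambda^{\sigma-2s}$ for $|\sigma|\le1$. Integrating in $x$ proves the first bound in \eqref{square}. For the second, we average over rotations of $(x',\xi')$, apply \eqref{rot}, and use that
\[
\int_\R\jb t^{-3/2}\Big\langle\frac{x'+2\xi't}{\jb t}\Big\rangle^{-1}dt\lesssim\frac{\log(2+|\xi'|)}{\jb{\xi'}} .
\]
To check this last inequality, observe that the region $\jb t\sim2^j$ contributes at most a constant times $2^{-j/2}$ times the right-hand side.
\end{proof}

\section{Cauchy theory for the forced equation}\label{sec:cauchy}

If \eqref{H} holds, then
\begin{equation}\label{fL4}
\norm{P_\lambda f}_{L^4_{t,x}(J)}^2\le\norm{P_\lambda f}_{L^2_tL^\infty_x(J)}\norm{P_\lambda f_0}_{L^2}\le A^2\lambda^{2a-\frac12}.
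\end{equation}
Hence $f\in L^4_{t,x}(J)$, and $v=u-f$ should solve the forced equation $i\partial_tv+\Delta v=\cN(v+f)$ in $L^2$, with $v(0)=0$. We show that a bound on the mass of $v$ is all that is needed, as in \cite{KMV,Camps}.

\begin{lemma}[Stability]\label{lem:stab}
For every $S$ there are $\epsilon(S)>0$ and $C_1(S)$ with the following property. Let $u,\tilde u\in L^4_{t,x}(I)$ satisfy $u=h+\cI\cN(u)$ and $\tilde u=\tilde h+\cI\cN(\tilde u)$. If $\norm{\tilde u}_{L^4_{t,x}}\le S$ and $\norm{h-\tilde h}_{L^4_{t,x}}\le\epsilon(S)$, then $\norm{u-\tilde u}_{L^4_{t,x}}\le C_1(S)\norm{h-\tilde h}_{L^4_{t,x}}$.
\end{lemma}

\begin{proof}
Split $I$ into $O(1+S^4)$ consecutive intervals $I_m$ on which $\norm{\tilde u}_{L^4_{t,x}}\le c_0$, and let $d_m=\norm{u-\tilde u}_{L^4_{t,x}(I_m)}$. The Strichartz estimate gives
\[
d_m\le\norm{h-\tilde h}_{L^4_{t,x}}+C\sum_{l\le m}(c_0^2+d_l^2)d_l ,
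\]
and the same holds if $I_m$ is replaced by an initial part of it. If $Cc_0^2\le1/4$ and $\epsilon(S)$ is small, a continuity argument and induction on $m$ yield $d_m\le2^m\norm{h-\tilde h}_{L^4_{t,x}}$.
\end{proof}

\begin{proposition}[A uniform mass bound implies scattering]\label{prop:cond}
Assume \eqref{H}. Let $f_n=P_{\le n}f$, and let $u_n$ be the global smooth solution with data $P_{\le n}f_0$. If
\[
B:=\sup_n\norm{u_n-f_n}_{L^\infty_tL^2_x(J)}<\infty,
\]
then the conclusions of Theorem~\ref{thm:det} hold.
\end{proposition}

\begin{proof}
By time reversal we may assume that $\min J=0$. Split $J$ into finitely many intervals, independent of $n$, on which $\norm{f_n}_{L^4_{t,x}}\le\epsilon(C(B))$. Let $[t_1,t_2]$ be contained in one of them, and let $\tilde u$ be the solution given by Theorem~\ref{thm:dodson} with $\tilde u(t_1)=(u_n-f_n)(t_1)$. Lemma~\ref{lem:stab} applies to $u_n$ and $\tilde u$, with $h-\tilde h=f_n$. Hence $(u_n)$ is bounded in $L^4_{t,x}(J)$.

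By \eqref{fL4}, $f_n\to f$ in $L^4_{t,x}(J)$. A second application of Lemma~\ref{lem:stab} shows that $(u_n)$ is a Cauchy sequence in this space. Its limit $u$ is a solution, and it is unique by the same lemma. Finally $\cN(u)\in L^{4/3}_{t,x}(J)$, so that $\int_0^te^{-it'\Delta}\cN(u)\,dt'$ is continuous in $L^2$ and converges as $t\to\sup J$.
\end{proof}

\section{Almost conservation laws}\label{sec:laws}

\subsection{Setting up the decomposition}
In this section and in Sections~\ref{sec:high}--\ref{sec:double}, $f_0$ belongs to $H^\infty=\bigcap_mH^m$ and satisfies \eqref{H} on an interval $J$ with $\min J=0$, and $u$ is the corresponding global smooth solution. \emph{Implicit constants depend only on $a$ and $A$.} For a large dyadic number $N$, we set
\begin{gather*}
M=N^{2a},\qquad K=N^{1+2a},\qquad \cM=M^{3/2}K,\qquad \Lambda=\log N,\\
L=\Lambda M\cM,\qquad R=\Lambda ML,\qquad \tau=N^{2a-\frac12},\qquad\delta=\Lambda N^{\frac{10a}3-\frac16}.
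\end{gather*}
The numbers $M$, $K^2$ and $\cM$ will be the sizes of the mass, the energy and the Morawetz action. Since $R/K=\Lambda^2N^{7a}$, the quantity
\begin{equation}\label{eta}
\eta:=\frac{R\delta}{K}+\frac{R^2\tau}{K^2}=\Lambda^3N^{\frac{31a}3-\frac16}+\Lambda^4N^{16a-\frac12}
\end{equation}
decays like a negative power of $N$. This is where we use $a<1/62$.

Let $w$ be the solution of
\[
i\partial_tw+\Delta w=P_{>R}\cN(w)+P_{\le R}\cN(u),\qquad w(0)=P_{\le N}f_0 .
\]
By the usual subcritical theory, $w$ is continuous with values in $H^\infty$, and it exists as long as its $H^1$ norm stays bounded. Define
\[
g=P_{>N}f,\qquad y=u-g-w,\qquad z=g+y,\qquad F=\cN(w+z)-\cN(w).
\]
Then
\begin{equation}\label{system}
\begin{aligned}
i\partial_tw+\Delta w&=\cN(w)+e,& e&=P_{\le R}F,\\
i\partial_ty+\Delta y&=P_{>R}F,& y(0)&=0 .
\end{aligned}
\end{equation}
In particular, $y$ has spectrum in $\{|\xi|\ge R\}$. We split $F=F_g+F_y+F_2$, where
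\[
F_g=2|w|^2g+w^2\bar g,\qquad F_y=2|w|^2y+w^2\bar y,\qquad |F_2|\lesssim|w||z|^2+|z|^3 .
\]
By \eqref{H} and the Gagliardo--Nirenberg inequality, $\norm{w(0)}_{L^2}^2\lesssim M$ and $E(w(0))\lesssim K^2$.

From now on, spacetime norms are taken over $[0,T]\times\R^2$, where $T\in J$ is a finite time up to which $w$ exists. We measure high frequency waves with
\[
\norm{h}_Y=\sup_{x_0\in\R^2}\norm{w\,h^{x_0}}_{L^2_{t,x}} .
\]
By Minkowski's inequality, $\norm{(D_1w)(D_2h)^{x_0}}_{L^2_{t,x}}\le|||D_1|||\,|||D_2|||\,\norm h_Y$. The \emph{bootstrap assumptions} are
\begin{gather}
\big|\norm{w(t)}_{L^2}^2-\norm{w(0)}_{L^2}^2\big|\le M,\qquad|E(w(t))-E(w(0))|\le K^2\qquad(0\le t\le T),\label{B1}\\
\big\||\nabla|^{1/2}|w|^2\big\|_{L^2_{t,x}}^2\le\Lambda\cM,\label{B2}\\
\norm{P_{>R/16}w}_Y\le1,\label{B3}\\
\norm y_Y+\norm y_{L^4_{t,x}}^2\le\tau .\label{B4}
\end{gather}
They are in force until the end of Section~\ref{sec:double}, and $N$ is assumed large in terms of $a$ and $A$.

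Let us record some consequences. From \eqref{H}, \eqref{fL4}, \eqref{B1} and \eqref{B4},
\begin{equation}\label{zbound}
\norm z_Y+\norm z_{L^4_{t,x}}^2\lesssim\tau .
\end{equation}
From \eqref{B2}, the Sobolev embedding and interpolation with the mass,
\begin{equation}\label{L48}
\norm w_{L^4_tL^8_x}\lesssim(\Lambda\cM)^{1/4}\le R^{1/4},\qquad\norm w_{L^6_tL^4_x}^2\lesssim(\Lambda\cM M)^{1/3}.
\end{equation}
Therefore
\begin{equation}\label{Fg}
\norm{F_g}_{L^1_tL^2_x}\lesssim\norm w_{L^6_tL^4_x}^2\norm g_{L^{3/2}_tL^\infty_x}\lesssim(\Lambda\cM M)^{1/3}N^{a-\frac12}\le\delta .
\end{equation}
Finally, the embedding $\dot W^{1,1}\subset L^2$, applied to $w^3$ and then to $w^4$, gives
\begin{equation}\label{L68}
\norm w_{L^\infty_tL^6_x}^3\lesssim K^2,\qquad\norm w_{L^\infty_tL^8_x}^2\lesssim K^{3/2}.
\end{equation}

\subsection{Mass, momentum and energy increments}
Let $\Omega(x)=x/|x|$. We denote by $\cW$ the set consisting of the constant function $1$ and of the functions $b=\Omega_m*\nu(t)$, where $m\in\{1,2\}$ and $\nu$ is real with $\norm\nu_{L^\infty_tL^1_x}\le1$. These weights appear in the Morawetz identity. The set $\cW$ is invariant under translations, and its elements satisfy
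\begin{equation}\label{weights}
|b|\le1,\qquad\norm{P_{>R/16}b}_{L^\infty_tL^4_x}\lesssim R^{-1/2}.
\end{equation}
The second bound follows by scaling from $|P_{>1}\Omega|\lesssim\jb x^{-1}$.

The next lemma handles the terms that are linear in $y$. Estimating them in absolute value would require $\norm w_{L^4_{t,x}}$, so we use their frequency support.

\begin{lemma}\label{lem:key}
If $b\in\cW$ and $|||D|||\lesssim1$, then
\[
\int_0^T\Big|\int b\,\bar w\,D(F_y+F_2)\,dx\Big|dt\lesssim\tau .
\]
\end{lemma}

\begin{proof}
We may assume that $D$ is the translation by some $x_0$. By \eqref{zbound},
\[
\iint|w||F_2^{x_0}|\lesssim\norm{wz^{x_0}}_{L^2_{t,x}}\big(\norm{wz}_{L^2_{t,x}}+\norm z_{L^4_{t,x}}^2\big)\lesssim\tau^2 .
\]
The contribution of $F_y$ is a sum of integrals of products of five factors: $b$, three translates of $w$ or $\bar w$, and a translate of $y$ or $\bar y$. If $P_{\le R/16}$ is applied to each of the first four factors, their product has spectrum in $\{|\xi|\le R/2\}$, and the integral in $x$ vanishes. We insert these projections one at a time, starting with $b$. The first error contains $P_{>R/16}b$. By \eqref{weights} and \eqref{L48}, it is at most a constant times
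\[
\norm{P_{>R/16}b}_{L^\infty_tL^4_x}\norm w_{L^4_tL^8_x}^2\norm y_Y\lesssim\tau .
\]
Each of the three other errors contains $P_{>R/16}w$. We pair this factor with one of the two remaining copies of $w$, and $y$ with the other. This gives the bound $\norm{P_{>R/16}w}_Y\norm y_Y\le\tau$.
\end{proof}

\begin{proposition}\label{prop:incr}
For $b\in\cW$ and $m\in\{1,2\}$,
\begin{gather}
\int_0^T\Big|\int b\,\bar w\,e\,dx\Big|dt\lesssim\eta M^{1/2},\label{mass}\\
\int_0^T\Big|\int b\,\re(\bar e\,\partial_mw-\bar w\,\partial_me)\,dx\Big|dt\lesssim\eta M^{1/2}K,\label{mom}\\
\int_0^T\Big|\frac d{dt}E(w)\Big|dt\lesssim\eta K^2 .\label{energy}
\end{gather}
\end{proposition}

\begin{proof}
Write $e=e_g+e'$, with $e_g=P_{\le R}F_g$. By \eqref{Fg}, $\norm{e_g}_{L^1_tL^2_x}\lesssim\delta$ and $\norm{\nabla e_g}_{L^1_tL^2_x}\lesssim R\delta$. Since $|F_y+F_2|\lesssim|w|(|wy|+|z|^2)+|z|^3$, it follows from \eqref{B4}, \eqref{zbound}, \eqref{L48} and Bernstein's inequality that
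\begin{equation}\label{eprime}
\norm{e'}_{L^{4/3}_tL^{8/5}_x}\lesssim R^{1/4}\tau .
\end{equation}

\smallskip\noindent\textbf{Mass.}
By Lemma~\ref{lem:key} with $D=P_{\le R}$, the left-hand side of \eqref{mass} is $O(M^{1/2}\delta+\tau)$.

\smallskip\noindent\textbf{Momentum.}
The contribution of $e_g$ is $O(K\delta+M^{1/2}R\delta)$. For $e'$, we write
\[
\re(\overline{e'}\,\partial_mw-\bar w\,\partial_me')=\partial_m\re(\bar we')-2\re(\bar w\,\partial_me').
\]
The last term contributes $O(R\tau)$, by Lemma~\ref{lem:key} with $D=R^{-1}\partial_mP_{\le R}$. In the other one we integrate by parts and use $|\nabla b|\lesssim|x|^{-1}*|\nu|$. For any $x_0$, separating the regions $|x-x_0|\ge1/R$ and $|x-x_0|<1/R$, we find
\[
\int\frac{|w||e'|}{|x-x_0|}dx\lesssim\norm w_{L^8}\big(R^{1/2}\norm{e'}_{L^{8/5}}+R^{-3/4}\norm{e'}_{L^\infty}\big)\lesssim R^{1/2}\norm w_{L^8}\norm{e'}_{L^{8/5}} .
\]
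By \eqref{L48} and \eqref{eprime}, the time integral of the right-hand side is $O(R\tau)$.

\smallskip\noindent\textbf{Energy.}
We have
\[
\frac d{dt}E(w)=\im\int\big(-\Delta\bar w+\overline{\cN(w)}\big)\,e\,dx .
\]
By \eqref{L68}, $e_g$ contributes $O(KR\delta+K^2\delta)$. The term $\int\Delta\bar w\,e'$ contributes $O(R^2\tau)$, by Lemma~\ref{lem:key} with $b=1$ and $D=R^{-2}\Delta P_{\le R}$. Lastly,
\[
\iint|w|^3|e'|\le\norm w_{L^\infty_tL^8_x}^2\norm w_{L^4_tL^8_x}\norm{e'}_{L^{4/3}_tL^{8/5}_x}\lesssim K^{3/2}R^{1/2}\tau\le R^2\tau .
\]
The three estimates now follow from the definition \eqref{eta} of $\eta$.
\end{proof}

\subsection{Modified interaction Morawetz}
For $\theta\in S^1$, write $x=\sigma\theta+r\theta^\perp$. Given two functions $\phi,\varphi$, let
\begin{gather*}
B_\theta(\phi,\varphi)(t)=\int_{\R^3}\Big|\partial_\sigma\big(\phi(t,\sigma\theta+r\theta^\perp)\,\bar\varphi(t,\sigma\theta+r'\theta^\perp)\big)\Big|^2d\sigma\,dr\,dr',\\
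\cB(\phi,\varphi)=\sup_{x_0}\int_0^T\!\!\int_{S^1}B_\theta(\phi^{x_0},\varphi)\,d\theta\,dt .
\end{gather*}

\begin{lemma}\label{lem:product}
If the symbol of $D_1$ is supported in $\{|\xi|\le\mu\}$, then for every multiplier $D_2$ and every $x_0$,
\[
\big\|\nabla\big(D_1\phi\;\overline{D_2\varphi^{x_0}}\big)\big\|_{L^2_{t,x}}\lesssim|||D_1|||\,|||D_2|||\,\big(\mu\,\cB(\phi,\varphi)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The quantity $\cB^{1/2}$ is a translation invariant seminorm in each argument. By Minkowski's inequality, it suffices to prove that $\norm{\nabla(\phi\bar\varphi)}^2_{L^2_{t,x}}\lesssim\mu\cB(\phi,\varphi)$ when $\phi$ has spectrum in $\{|\xi|\le\mu\}$. Bernstein's inequality in the variable $r$, evaluated at $r=r'$, gives $\norm{\theta\cdot\nabla(\phi\bar\varphi)}_{L^2_x}^2\lesssim\mu B_\theta(\phi,\varphi)$. We conclude by integrating in $\theta$ and $t$.
\end{proof}

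\begin{proposition}\label{prop:mor}
We have
\begin{equation}\label{mor1}
\big\||\nabla|^{1/2}|w|^2\big\|_{L^2_{t,x}}^2+\cB(w,w)\lesssim\cM .
\end{equation}
Moreover, let $i\partial_t\varphi+\Delta\varphi=G$, where $\varphi,G\in C_tL^2_x$ have spectrum in $\{|\xi|\lesssim\lambda\}$ and $\lambda\ge K$. Then
\begin{equation}\label{mor2}
\cB(w,\varphi)\lesssim M\lambda\Big(\norm\varphi_{L^\infty_tL^2_x}^2+\sup_{x_0}\norm{\varphi^{x_0}G}_{L^1_{t,x}}\Big).
\end{equation}
\end{proposition}

\begin{proof}
We follow the computation of \cite{PV} (see also \cite{CGT}), keeping track of the sources. Let $\phi\in C_tH^\infty_x$ solve $i\partial_t\phi+\Delta\phi=\iota\,\cN(\phi)+G_\phi$, with $\iota\in\{0,1\}$. Set
\[
\rho_\phi=|\phi|^2,\qquad j_\phi=2\im(\bar\phi\nabla\phi),\qquad \mathsf T_\phi=4\re(\nabla\bar\phi\otimes\nabla\phi)-\nabla^2\rho_\phi+\iota\rho_\phi^2\operatorname{Id}.
\]
The local conservation laws read
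\begin{align*}
\partial_t\rho_\phi+\operatorname{div}j_\phi&=m_\phi:=2\im(\bar\phi G_\phi),\\
\partial_tj_\phi+\operatorname{div}\mathsf T_\phi&=p_\phi:=2\re(\overline{G_\phi}\nabla\phi-\bar\phi\nabla G_\phi).
\end{align*}
Let $\rho^\theta,j^\theta,\mathsf T^\theta$ be the functions of $\sigma$ obtained by integrating $\rho$, $\theta\cdot j$ and $\theta\cdot\mathsf T\theta$ in $r$. For two such solutions $\phi$ and $\varphi$, consider
\[
\mathcal A(t)=\int_{S^1}\iint\operatorname{sgn}(\sigma-\sigma')\big(j^\theta_\phi(\sigma)\rho^\theta_\varphi(\sigma')-\rho^\theta_\phi(\sigma)j^\theta_\varphi(\sigma')\big)\,d\sigma\,d\sigma'd\theta .
\]
Since $\int_{S^1}\operatorname{sgn}(x\cdot\theta)\,\theta\,d\theta=4\Omega(x)$, we obtain
\begin{equation}\label{virial}
\begin{aligned}
\mathcal A'(t)=2\int_{S^1}\mathcal D_\theta\,d\theta
&+4\int\big((\Omega*\rho_\varphi)\cdot p_\phi-(\Omega*j_\varphi)\,m_\phi\big)dx\\
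&+4\int\big((\Omega*\rho_\phi)\cdot p_\varphi-(\Omega*j_\phi)\,m_\varphi\big)dx ,
\end{aligned}
\end{equation}
where $\Omega*j=\sum_m\Omega_m*j_m$ and
\[
\mathcal D_\theta=\int\big(\mathsf T^\theta_\phi\rho^\theta_\varphi+\mathsf T^\theta_\varphi\rho^\theta_\phi-2j^\theta_\phi j^\theta_\varphi\big)\,d\sigma .
\]
We drop the non-negative terms containing $\iota$, and integrate the terms $\partial_\sigma^2\rho^\theta$ by parts. Next we use the identity
\[
|\partial_\sigma(\phi\bar\varphi)|^2=|\partial_\sigma\phi|^2|\varphi|^2+|\phi|^2|\partial_\sigma\varphi|^2+2\re(\bar\phi\,\partial_\sigma\phi\;\bar\varphi\,\partial_\sigma\varphi),
\]
with $\phi$ evaluated at $(\sigma,r)$ and $\varphi$ at $(\sigma,r')$. This gives $\mathcal D_\theta\ge4B_\theta(\phi,\varphi)$.

When $\phi=\varphi$, the Cauchy--Schwarz inequality $(j^\theta_\phi)^2\le4\rho_\phi^\theta\int|\partial_\sigma\phi|^2dr$ also gives $\mathcal D_\theta\ge2\int|\partial_\sigma\rho_\phi^\theta|^2d\sigma$. By Plancherel's theorem in polar coordinates, the integral in $\theta$ of this last quantity is a positive multiple of $\norm{|\nabla|^{1/2}\rho_\phi}_{L^2}^2$.

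We now integrate \eqref{virial} over $[0,T]$, with $\phi=w^{x_0}$. Recall that $\norm{\rho_w}_{L^1}\lesssim M$ and $\norm{j_w}_{L^1}\lesssim M^{1/2}K$. If $\varphi=w$, then $|\mathcal A|\lesssim\cM$, and the source terms contribute $O(\eta\cM)$ by \eqref{mass} and \eqref{mom}. This proves \eqref{mor1}.

For \eqref{mor2}, let $X=\norm\varphi_{L^\infty_tL^2_x}^2$, so that $\norm{j_\varphi}_{L^1}\lesssim\lambda X$ and $|\mathcal A|\lesssim M\lambda X$. By \eqref{mass} and \eqref{mom}, the sources of $w$ contribute $O(\eta M^{1/2}\lambda X)$. On functions with spectrum in $\{|\xi|\lesssim\lambda\}$, the gradient acts as a convolution whose kernel has total variation $O(\lambda)$. Hence the sources of $\varphi$ contribute at most a constant times
\[
M\norm{p_\varphi}_{L^1_{t,x}}+M^{1/2}K\norm{m_\varphi}_{L^1_{t,x}}\lesssim M\lambda\sup_{x_0}\norm{\varphi^{x_0}G}_{L^1_{t,x}} .\qedhere
\]
\end{proof}

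\section{Almost-sure global well-posedness and scattering}\label{sec:boot}

\subsection{The high frequencies of $w$}\label{sec:high}
For $j\ge0$, let
\[
r_j=(1+2^{-j})L,\qquad h_j=2^{-j-1}L,\qquad\text{so that}\quad r_{j+1}+2h_{j+1}=r_j .
\]
Let $\chi_j$ be the convolution of the indicator function of $[-r_j-h_j/2,r_j+h_j/2]$ with a standard mollifier supported in $[-h_j/2,h_j/2]$. Let $S_j$ be the multiplier with symbol $\chi_j(\xi_1)\chi_j(\xi_2)$, and set
\[
w_j^-=S_jw,\qquad w_j^+=(1-S_j)w .
\]
We shall use the following properties.
\begin{itemize}
\item $|||S_j|||\lesssim(1+j)^2$, and the symbol of $S_j$ is supported in $\{|\xi|\le4L\}$.
\item $S_j$ is bounded on $L^4$ and on $L^{4/3}$ uniformly in $j$. Indeed, it is an average of sharp projections onto rectangles.
\item The supports of the symbols of $S_{j+1}$ and $1-S_j$ are at distance at least $h_{j+1}$. In particular $w_j^+=(1-S_j)w_{j+1}^+$.
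\end{itemize}

\begin{proposition}\label{prop:high}
We have $\norm{w_0^+}_{L^4_{t,x}}\lesssim\Lambda^{-1/2}$.
\end{proposition}

\begin{proof}
Let $A_j(I)=\norm{w_j^+}_{L^4_{t,x}(I)}$ and $A_j=A_j([0,T])$. We estimate $A_j$ in terms of $A_{j+2}$.

\smallskip\noindent\textbf{Step 1: a bound for free waves.}
Let $\varphi=e^{it\Delta}(1-S_j)\phi$. We claim that
\begin{equation}\label{katoj}
\norm{w^-_{j+1}\varphi}_{L^2_{t,x}}\lesssim4^jM^{1/2}\norm\phi_{L^2}.
\end{equation}
Let $\lambda_0\in[32L,64L)$ be dyadic. The product $w_{j+1}^-\overline{P_{\le\lambda_0}\varphi}$ has spectrum in $\{|\xi|\ge h_{j+1}\}$. By Lemma~\ref{lem:product} and \eqref{mor2}, its $L^2_{t,x}$ norm is at most a constant times
\[
h_{j+1}^{-1}(1+j)^2(L\cdot ML)^{1/2}\norm\phi_{L^2}.
\]
For $\lambda>\lambda_0$, the product $w_{j+1}^-\overline{P_\lambda\varphi}$ has spectrum in $\{|\xi|\gtrsim\lambda\}$, and its norm is at most a constant times $\lambda^{-1}(1+j)^2(L\cdot M\lambda)^{1/2}\norm\phi_{L^2}$. Summing these bounds proves \eqref{katoj}.

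\smallskip\noindent\textbf{Step 2: decomposition of the nonlinearity.}
We have the algebraic identity
\[
\cN(w)=w_{j+1}^-\big(2|w|^2-w_{j+1}^-\bar w\big)+w_{j+1}^+\big(w_{j+1}^+\overline{w_{j+2}^-}\big)+(w_{j+1}^+)^2\,\overline{w_{j+2}^+}.
\]
Let $H_1$ be the sharp projection of the first bracket onto $\{|\xi|\ge h_{j+1}\}$. Once $1-S_j$ is applied, this bracket may be replaced by $H_1$. Let $H_2$ be the second bracket, which has spectrum in $\{|\xi|\ge h_{j+2}\}$. By \eqref{mor1} and Lemma~\ref{lem:product},
\begin{equation}\label{H12}
\norm{H_1}_{L^2_{t,x}}+\norm{H_2}_{L^2_{t,x}}\lesssim h_j^{-1/2}\cM^{1/2}+h_j^{-1}(1+j)^4(L\cM)^{1/2}\lesssim4^j(\cM/L)^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 3: estimate on short intervals.}
Let $c=(K/L)^{1/3}$, which tends to $0$ as $N\to\infty$. Split $[0,T]$ into at most $1+c^{-4}A_{j+2}^4$ intervals $I$ on which $A_{j+2}(I)\le c$. On these intervals we also have $A_{j+1}(I)\lesssim c$. By \eqref{B1}, $\norm{w_j^+}_{L^\infty_tL^2_x}\lesssim K/L=c^3$.

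We apply $1-S_j$ to the first equation in \eqref{system}, and use Duhamel's formula on $I$. Note that
\[
|F_y|\lesssim|w_{j+1}^-||wy|+|w_{j+1}^+||wy| .
\]
The terms containing the factor $w_{j+1}^-$, namely $w_{j+1}^-H_1$ and the first part of $F_y$, are estimated by \eqref{katoj} and Lemma~\ref{lem:dual}. We place $F_g$ in $L^1_tL^2_x$, and all the other terms in $L^{4/3}_{t,x}$. This gives
\[
A_j(I)\lesssim c^3+\beta_j(I),
\]
where
\[
\beta_j(I)=4^jM^{1/2}\big\||H_1|+|H_2|+|wy|\big\|_{L^2_{t,x}(I)}+\norm{F_g}_{L^1_tL^2_x(I)}+\norm{F_2}_{L^{4/3}_{t,x}(I)} .
\]

\smallskip\noindent\textbf{Step 4: iteration.}
By \eqref{zbound}, $\norm{F_2}_{L^{4/3}_{t,x}}\lesssim\tau^{3/2}$. All the time exponents in $\beta_j$ are smaller than $4$. Hence \eqref{H12}, \eqref{B4} and \eqref{Fg} yield
\[
\Big(\sum_I\beta_j(I)^4\Big)^{1/4}\lesssim16^j\Big((M\cM/L)^{1/2}+M^{1/2}\tau+\delta+\tau^{3/2}\Big)\lesssim16^j\Lambda^{-1/2}.
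\]
We sum the fourth powers of the bounds of Step 3. Since $c^{12}\le\Lambda^{-2}$, we obtain
\[
A_j^4\le Cc^8A_{j+2}^4+C\,2^{16j}\Lambda^{-2},
\]
with $C$ independent of $j$, $N$ and $T$. For large $N$ we have $Cc^8\le2^{-33}$, so that for every $m$,
\[
A_0^4\le2^{-33m}A_{2m}^4+2C\Lambda^{-2}.
\]
Now $\sup_mA_{2m}\lesssim\norm w_{L^4_{t,x}}$, which is finite because $T$ is. We conclude by letting $m\to\infty$.
\end{proof}

\subsection{Double bootstrap argument}\label{sec:double}

\begin{proposition}\label{prop:boot}
There is $N_0=N_0(a,A)$ such that the following holds for $N\ge N_0$. If \eqref{B1}--\eqref{B4} hold on $[0,T]$, then they hold with their right-hand sides divided by two, and $\norm y_{L^\infty_tL^2_x}\lesssim\tau$.
\end{proposition}

\begin{proof}
We have $\frac d{dt}\norm w_{L^2}^2=2\im\int\bar we\,dx$. Thus \eqref{B1} is improved by \eqref{mass} and \eqref{energy}, and \eqref{B2} is improved by \eqref{mor1}.

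Let $h$ have spectrum in $\{|\xi|\ge R/16\}$. Recall that $w_0^-$ has spectrum in $\{|\xi|\le4L\}$, and that $L/R\to0$. By Proposition~\ref{prop:high},
\begin{equation}\label{Ysplit}
\norm h_Y\lesssim\sup_{x_0}\big\|w_0^-\overline{h^{x_0}}\big\|_{L^2_{t,x}}+\Lambda^{-1/2}\norm h_{L^4_{t,x}},
\end{equation}
and the product on the right has spectrum in $\{|\xi|\gtrsim R\}$. We apply this to three functions $h$.

\smallskip\noindent\textbf{The high frequencies of $w$.}
Take $h=P_{>R/16}w=P_{>R/16}w_0^+$. By Lemma~\ref{lem:product}, \eqref{mor1} and Proposition~\ref{prop:high},
\[
\norm h_Y\lesssim R^{-1}(L\cM)^{1/2}+\Lambda^{-1}\lesssim\Lambda^{-1}.
\]
This improves \eqref{B3}.

\smallskip\noindent\textbf{Free waves.}
Take $h=e^{it\Delta}P_{>R}\phi$. We apply Lemma~\ref{lem:product} and \eqref{mor2} to each $P_\lambda h$, and get
\[
\norm h_Y\lesssim\Big(\sum_{\lambda\ge R/2}\lambda^{-1}(LM\lambda)^{1/2}+\Lambda^{-1/2}\Big)\norm\phi_{L^2}\lesssim\Lambda^{-1/2}\norm\phi_{L^2},
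\]
since $LM/R=\Lambda^{-1}$. We have $y=\cI(P_{>R}F)$ and $|F|\lesssim|w||wz|+|z|^3$. Lemma~\ref{lem:dual}, the Strichartz estimate and \eqref{zbound} therefore give
\begin{equation}\label{ystr}
\norm y_{L^\infty_tL^2_x}+\norm y_{L^4_{t,x}}\lesssim\Lambda^{-1/2}\tau+\tau^{3/2}\lesssim\tau .
\end{equation}

\smallskip\noindent\textbf{The remainder $y$.}
The function $P_\lambda y$ solves the linear equation with source $G=P_\lambda P_{>R}F$. By \eqref{B4} and \eqref{zbound},
\[
\sup_{x_0}\norm{(P_\lambda y)^{x_0}G}_{L^1_{t,x}}\lesssim\sup_{x_0}\norm{y^{x_0}F}_{L^1_{t,x}}\lesssim\norm y_Y\norm z_Y+\norm y_{L^4_{t,x}}\norm z_{L^4_{t,x}}^3\lesssim\tau^2 .
\]
Hence $\cB(w,P_\lambda y)\lesssim M\lambda\tau^2$, by \eqref{mor2} and \eqref{ystr}. Summing over $\lambda\ge R/2$ as above, we deduce from \eqref{Ysplit} that $\norm y_Y\lesssim\Lambda^{-1/2}\tau$. Together with \eqref{ystr}, this gives
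\[
\norm y_Y+\norm y_{L^4_{t,x}}^2\lesssim\Lambda^{-1/2}\tau+\tau^2,
\]
which improves \eqref{B4}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:det} and~\ref{thm:main}}

Suppose first that $f_0\in H^\infty$ satisfies \eqref{H} and that $\min J=0$. Fix a dyadic $N\ge N_0(a,A)$, depending only on $a$ and $A$. The left-hand sides of \eqref{B1}--\eqref{B4} vanish at $T=0$. They depend continuously on $T$, because $w$ and $y$ are continuous with values in $H^\infty$. Moreover, \eqref{B1} bounds the $H^1$ norm of $w$. By Proposition~\ref{prop:boot} and a continuity argument, $w$ exists on all of $J$, and \eqref{B1}--\eqref{B4} hold for every $T\in J$. Since $u-f=w+y-P_{\le N}f$, we obtain
\[
\norm{u-f}_{L^\infty_tL^2_x(J)}\lesssim N^a+\tau\le C(a,A).
\]
Negative times are treated by applying this bound to $\bar u(-t)$.

Now let $f_0$ be any distribution satisfying \eqref{H}. The functions $P_{\le n}f_0$ belong to $H^\infty$, and satisfy \eqref{H} with a constant independent of $n$. The bound just proved is then the assumption of Proposition~\ref{prop:cond}. This proves Theorem~\ref{thm:det}.

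Finally, let $f_0$ and $s$ be as in Theorem~\ref{thm:main}, and choose $a$ with $-s<a<1/62$. For the microlocal randomization, Proposition~\ref{prop:random} shows that \eqref{H} holds almost surely with $J=\R$. Theorem~\ref{thm:det} then gives the result, with
\[
u_\pm=\lim_{t\to\pm\infty}e^{-it\Delta}\big(u(t)-e^{it\Delta}f_0^\omega\big).
\]
For the Wiener randomization, \eqref{H} holds almost surely on $[-n,n]$ for every integer $n$. By uniqueness, the solutions given by Theorem~\ref{thm:det} on these intervals agree where they overlap, and they define a global solution. \qed

\end{document}
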